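\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry,enumerate,hyperref}
\def\W{\mathcal{W}}
\def\S{\mathcal{S}}
\def\G{\mathcal{G}}
\def\D{\mathcal{D}}
\def\LL{\mathcal{L}}
\def\RR{\mathcal{R}}
\def\HH{\mathcal{H}}
\def\IR{\mathbb{R}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{On four-dimensional Ricci flows with compact tangent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Ricci flows on closed four-manifolds that have a compact tangent flow, either at a finite singular time or at infinity. Chan, Ma, and Zhang showed that such a tangent flow is unique if it is smooth. We prove: (1) that it is always unique, with no condition on its orbifold points or on the bubbles forming there; (2) a \L ojasiewicz-type inequality for Perelman's entropy which remains valid across arbitrary bubble trees; (3) that the volumes of closed Einstein four-manifolds with $\Ric=3g$ can accumulate only at $0$.
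\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By Bamler's theory \cite{Bam20a,Bam20b,Bam20c}, the tangent flows of a noncollapsed Ricci flow are shrinking solitons with a singular set of codimension at least four. In dimension four they are orbifolds with isolated singular points. As with tangent cones of minimal surfaces \cite{S83}, a basic question is whether the tangent flow depends on the sequence of scales.

Chan--Ma--Zhang \cite{CMZ} proved uniqueness when one tangent flow is closed and smooth, using the \L ojasiewicz inequality of Sun--Wang \cite{SW15}. Finer descriptions of these flows are due to Choi--Lai \cite{CL} and Li \cite{Li1}. Uniqueness has since been proved for cylinders \cite{CM,FL,BL}, for generalized cylinders \cite{Li2}, and for smooth asymptotically conical shrinkers \cite{LYZ}. These results do not cover general compact orbifold shrinkers. Compact singular tangent flows do occur: Deruelle--Ozuch \cite{DO} constructed ancient flows on closed four-manifolds with spherical orbifolds as tangent flows at infinity. These flows are not of Type I, and their time-slices are not close to any fixed smooth metric.

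In this article we remove the smoothness assumption from the main theorems of \cite{CMZ} in dimension four, the first dimension in which it is a restriction. Let $(M^4,g_t)$ be a Ricci flow on a closed connected manifold. There are two settings.
\begin{enumerate}[(1)]
\item The flow is defined on $(-\infty,0]$, and $\nu_t$ is the conjugate heat kernel based at a point $(p_0,0)$. Its Nash entropy is assumed to be bounded. Tangent flows at infinity are the $\mathbb F$-limits of $(\tau_n^{-1}g_{\tau_nt},\nu_{\tau_nt})$ with $\tau_n\to\infty$.
\item The flow is defined on $[-T,0)$, and $\nu_t$ is a singular conjugate heat kernel, that is, a limit of conjugate heat kernels whose base times tend to $0$. Tangent flows are the corresponding limits with $\tau_n\to0$.
\end{enumerate}
A tangent flow is called \emph{compact} if its time-slices are compact. Our main results are the following.

\begin{Theorem}[Uniqueness of compact tangent flow at infinity]\label{main1}
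In setting (1), suppose that one tangent flow at infinity is compact. Then all tangent flows at infinity, for all base points and all sequences of scales, are isometric to it.
\end{Theorem}

\begin{Theorem}[Uniqueness of compact tangent flow at the singular time]\label{main2}
In setting (2), suppose that one tangent flow is compact. Then the flow has only one singular conjugate heat kernel, and all its tangent flows at time $0$ are isometric.
\end{Theorem}

Nothing is assumed about the orbifold groups or the integrability of the shrinker, and no classification of Ricci-flat ALE spaces is used.

The proof also gives convergence in a fixed gauge. Put $s=\log|t|$ in setting (1) and $s=-\log|t|$ in setting (2). Let $f$ be the potential of $\nu_t$. The \emph{modified flow} $\bar g_s$ is the pull-back of $|t|^{-1}g_t$ by the flow of $-\nabla f$. We write $\log_j$ for the $j$-fold iterated logarithm and
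\[
\psi_j(x):=1/\log_j(1/x),\qquad 0<x\ll1 .
\]

\begin{Corollary}\label{rate}
Let $(X,g_o,f_o)$ be the compact shrinker in Theorem \ref{main1} or Theorem \ref{main2}. For each compact domain $K\subset X_{\rm reg}$ there are $j$ and an embedding $\iota:K\to M$ such that $\|\iota^*\bar g_s-g_o\|_{C^k(K)}\le C_k/\log_js$ for all $k$ and all large $s$.
\end{Corollary}

The main tool is the next inequality, in which the topology of the manifolds may vary.

\begin{Theorem}[\L ojasiewicz inequality across bubbling]\label{loj}
Let $(M_n^4,g_{n,t})_{t\in[-T_n,0)}$, $T_n\to\infty$, be closed Ricci flows with (possibly singular) conjugate heat kernels based at time $0$. Suppose that their entropies satisfy $\W_n(\tau)\to\Theta>-\infty$ for all $\tau>0$, and that they $\mathbb F$-converge to a compact shrinker. Then, after passing to a subsequence, there are $j$ and $\tau_n\in[1,e]$ such that $E_n:=|\W_n(\tau_n)-\Theta|$ either vanishes or satisfies
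\[
\psi_j'(E_n)\,\big(\W_n(1)-\W_n(e)\big)^{1/2}\ge1 .
\]
\end{Theorem}

\begin{Corollary}\label{finite}
For all $Y,D<\infty$, the entropy takes only finitely many values on closed four-dimensional normalized Ricci shrinkers with entropy at least $-Y$ and diameter at most $D$. In particular, for each $v>0$, only finitely many numbers in $[v,\infty)$ are volumes of closed four-manifolds with $\Ric=3g$.
\end{Corollary}

Let us describe the method and its sources. At a well-chosen time the flow is close to a tree of Ricci-flat ALE orbifolds attached to the shrinker, as in the Einstein case \cite{BKN,Ba,Oz}. Solving the soliton equation modulo obstructions, in the manner of Biquard \cite{Bi} and Ozuch \cite{Oz}, reduces the entropy to a function of finitely many parameters, among them the neck lengths $L_e$. This function need not be analytic in $e^{-L_e}$, but it is quasianalytic in the sense of Ilyashenko \cite{Il}.

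The closest earlier work is the preprint \cite{OA}. It continues neck lengths to quadratic complex domains, proves a path selection theorem for essentially the class of functions used here, and deduces that on a fixed Ricci-flat tree the Einstein--Hilbert functional is $o(\cdot)$ of a weighted sup norm of the Ricci tensor. An estimate of that form does not bound the length of a gradient line. For uniqueness we need an integrable modulus in the sense of Kurdyka \cite{Ku}, taken from a countable list that does not depend on the tree, and we need the $L^2$ norm of the gradient without even a logarithmic loss. We prove these statements directly and use no result of \cite{OA}.

We do not treat noncompact tangent flows, or singular ones in higher dimensions, where bubbles need not be orbifolds. We also do not know whether the rate in Corollary \ref{rate} can be improved.

Section 2 collects background and notation. Section 3 extracts the bubble tree, and Section 4 carries out the finite-dimensional reduction. Theorem \ref{loj} and Corollary \ref{finite} are proved in Section 5, and the uniqueness results in Section 6. The appendices contain the finite-dimensional analysis.

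\section{Preliminaries}

\subsection{Perelman's entropy}

Write $\tau=-t$ and $d\nu_t=(4\pi\tau)^{-2}e^{-f}dg_t$, and set
\[
\Phi=\tau(\Ric+\nabla^2f)-\tfrac12g,\qquad w=\tau(2\Delta f-|\nabla f|^2+R)+f-4,\qquad \W(\tau)=\int w\,d\nu_t .
\]
Perelman's computations \cite{Per} and the Bianchi identity give
\begin{gather}
\tau\W'(\tau)=-2\int|\Phi|^2d\nu_t,\qquad dw=2\operatorname{div}\Phi-2\Phi(\nabla f),\label{id1}\\
(\partial_t+\Delta-2\nabla f\cdot\nabla)w=2|\Phi|^2/\tau,\qquad (\partial_t-\Delta_L)\Phi=-\nabla^2w .\label{id2}
\end{gather}
The last identity follows by taking the Hessian of $(\partial_t-\Delta)(\tau f)=-w-2$. Under lower bounds for the Nash entropy and for $\tau R$ we have
\begin{equation}\label{apriori}
f\ge-C,\quad \int f^2d\nu_t\le C,\quad \int_{2t}^t\!\int\tau R^2\,d\nu\,dt\le C,\quad \operatorname{Var}_{\nu_t}(\chi)\le2\tau\int|\nabla\chi|^2d\nu_t ;
\end{equation}
see \cite{Bam20a}, \cite[Section 6]{Bam20c}, and \cite{HN}.

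For a pair $u=(g,f)$ on a single manifold we define $\nu,\Phi,w$ with $\tau=1$. Given $\Theta$, put
\begin{equation}\label{S}
\S(u)=\int(R+|\nabla f|^2+f-3-\Theta)\,d\nu-1 .
\end{equation}
Thus $\S=\W-\Theta$ if $\nu$ has mass one, and
\begin{equation}\label{dS}
d\S_u(\dot g,\dot f)=\int\Big(-\langle\Phi,\dot g\rangle+(w-\Theta)\big(\tfrac12\tr\dot g-\dot f\big)\Big)d\nu .
\end{equation}
For small $x$ the function $\psi_j'$ is decreasing and $\psi_j'(x)\le C\psi_j'(2x)$. As $x\to0$ we have $\psi_j'=o(\psi_{j+1}')$ and $\sqrt x\ll x\psi_j'(x)\to0$.

\subsection{Bamler's structure theory}

We use the following facts from \cite[Section 9]{Bam20b} and \cite[Theorems 2.4, 2.5, 2.16, 2.18, 2.46]{Bam20c}.

\begin{Theorem}[Bamler]\label{bam}
Consider closed four-dimensional Ricci flows on time intervals exhausting $(-\infty,0)$, with conjugate heat kernels based at time $0$ whose Nash entropies are bounded at a fixed scale. A subsequence $\mathbb F$-converges, and the following hold.
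\begin{enumerate}[(1)]
\item The convergence is smooth on the regular part of the limit. This part determines the limit, and its time-slices are connected and of full measure. Conversely, parabolic neighborhoods of fixed size, with bounded geometry and measure bounded below, subconverge into the regular part.
\item If $\W_n(\tau)$ has a limit independent of $\tau$, then the limit flow is that of a complete orbifold shrinker with isolated singularities.
\item If $R\ge-o(1)$ and $\iint|{\Ric}|^2d\nu\,dt\to0$ on compact time intervals, then the limit is the static flow on a complete Ricci-flat orbifold with isolated singularities.
\end{enumerate}
\end{Theorem}

By \emph{pseudolocality} we mean the combination of \cite{Per,Lu} and \cite[Theorem 2.47]{Bam20c}: bounded geometry on a ball at one time gives bounded geometry on a smaller two-sided parabolic neighborhood.

\subsection{Dulac functions}

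Let $D(\Lambda)=\{L\in\mathbb C:\re L>\Lambda,\ |\im L|<(\re L)^2/\Lambda\}$, and let $B\subset\mathbb C^m$ be a polydisc with real center. A \emph{subdomain} of $D(\Lambda)^k\times B$ is a set $D(\Lambda')^k\times B'$ with $\Lambda'>\Lambda$ and $B'\Subset B$. A \emph{Dulac function} of $k$ lengths is a holomorphic function $F(L,y)$ on $D(\Lambda)^k\times B$, real at real points and bounded on subdomains, such that for all $i\le k$ and all $N$, uniformly on subdomains,
\[
F=\sum_{l=0}^Ne^{-lL_i}P_{il}(L_i)+O(e^{-N\re L_i}).
\]
Here the $P_{il}$ are polynomials whose coefficients are Dulac functions of the other variables, and $P_{i0}$ has degree zero. Put
\[
|\nabla F|_*^2=|\partial_yF|^2+\sum_ie^{L_i}(\partial_{L_i}F)^2 .
\]

\begin{Theorem}\label{dulac}
Let $F$ be a Dulac function. There is no sequence of real points in a subdomain along which $0<|F|\to0$ and $\psi_j'(|F|)\,|\nabla F|_*\to0$ for every $j$.
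\end{Theorem}

The usual inequality $|\nabla F|_*\ge|F|^{1-\theta}$ is false in this class: consider $F=e^{-L}(1-yL)$ along $y=1/(L-1)$. We shall recognize Dulac functions by their monodromy.

\begin{Proposition}\label{criterion}
Let $F$ be bounded and holomorphic on $D(\Lambda)^k\times B$ and real at real points. Let $\mathsf D_iF$ be the increment of $F$ under $L_i\mapsto L_i+2\pi\sqrt{-1}$. Suppose that for all $i$ and $N$ there is $m$ such that $\mathsf D_i^mF=O(e^{-N\re L_i})$ on subdomains, for $\re L_i$ large. Then $F$ is a Dulac function.
\end{Proposition}

These two results are proved in the appendices.

\subsection{Trees and glued spaces}\label{trees}

A \emph{tree} is a finite rooted tree of orbifolds $(X_v,g_v,f_v)$, each with finitely many singular points. The root is a compact shrinker with $w=\Theta$. Every other vertex is Ricci-flat and ALE, with $f_v$ constant. Each singular point $e\in X_v$, with group $\Gamma_e$, is either \emph{joined} to the end of a child $X_{v'}$ with the same group, or left \emph{open}. We require $f_v$-harmonic coordinates $z$ on neighborhoods $\{0<|z|\le\rho\}/\Gamma_e$ of the singular points and on the ends $\{|z|\ge1/\rho\}/\Gamma_e$, in which
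\[
(g_{ij},f)=(\delta_{ij},f_e)+O(e^{-d/5})
\]
with all scale-invariant derivatives. Here $f_e$ is a constant and $d$ is the logarithmic distance from the boundary sphere. The rest of $X_v$ is its \emph{body}.

Given lengths $L_e$ for the joined points, form $N_L$ by connecting the bodies with necks $[-L_e,L_e]\times S^3/\Gamma_e$ and attaching $(-\infty,0]\times S^3/\Gamma_e$ at the open points. Let $(\sigma,\vartheta)$ be the neck coordinates and $d$ the distance to the bodies in the cylindrical metric. The scale $r$ equals $r_v$ on the body of $X_v$, where $r_{\rm root}=1$. On a neck from $v$ to $v'$ we put
\[
r=\rho\,r_ve^{\sigma-L_e},\qquad r_{v'}=\rho^2r_ve^{-2L_e},
\]
and $r=\rho\,r_ve^\sigma$ on an open neck. A pair $u=(g,f)$ on $N_L$ is recorded by its \emph{components} $U$. These are $(r_v^{-2}g,f)$ on bodies, and $(g_{ij},f)$ in the coordinates $x=r\vartheta$ on necks. We set
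\[
\|h\|_{k,\mu}=\|e^{\mu d}h\|_{H^k},\qquad\beta=10^{-5},
\]
using the cylindrical metric, and denote the corresponding space by $H^k_\mu$.

Let $U_0$ be obtained from the pairs $(g_v,f_v)$ by cutting off to $(\delta_{ij},f_e)$ near $d=L_e/4$ on each joined neck. Let $\chi_e$ be a cutoff supported in the neck $e$ and equal to $1$ for $d\ge1$. For small numbers $y_e$ and small $\Gamma_e$-invariant constant components $y_e'$, put
\[
U_0^y=U_0+\sum_e\chi_e\cdot(0,y_e)+\sum_{e\text{ joined}}e^{-4\beta L_e}\chi_e\,y_e' .
\]

\section{Bubble trees at good times}

Consider flows as in Theorem \ref{loj} and put $\delta_n^2=\W_n(1)-\W_n(e)$. By \eqref{id1} and the Hardy--Littlewood maximal inequality, we can choose $\tau_n\in[e^{1/3},e^{2/3}]$ such that, after rescaling to make $\tau_n=1$,
\begin{equation}\label{good}
\int|\Phi|^2d\nu_{-1}\le C\delta_n^2,\qquad \int_{-1-a}^{-1+a}\!\int|\Phi|^2d\nu_t\,dt\le Ca\,\delta_n^2\quad\text{for }0<a\le\tfrac1{10}.
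\end{equation}
Let $E_n=|\W_n(1)-\Theta|$ and $\eta=\eta_n=\delta_n+E_n$. We assume $\eta>0$ and write $\ell=\log(1/\eta)$.

\begin{Proposition}\label{tree}
After passing to a subsequence, there are a tree, lengths $L_{n,e}\to\infty$ with $L_{n,e}\le100\ell$, and pairs $u_n$ on $N_{L_n}$ such that, for each $k$ and all large $n$:
\begin{enumerate}[(a)]
\item $\|U_n-U_0^{y_n}\|_{k,10\beta}\to0$ for some $y_n\to0$ with $y'_{n,e}=0$;
\item $\|r^2(\Phi,w-\Theta)(u_n)\|_{k,3\beta}\le\eta^{0.9}$;
\item $\big||\S(u_n)|-E_n\big|\le\eta^2$;
\item $|d\S_{u_n}(\dot u)|\le C\eta\|\dot u\|_{L^2}+\eta^2\|\dot u\|_{L^\infty}$, with norms taken in the metric of $u_n$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We work at time $-1$ and build the tree downward from the root, which is the limit shrinker $(X,g_o,f_o)$. Fix a small $\epsilon$ and a singular point $x_0\in X$.

An \emph{annulus of radius $r$} is an embedding of $\{\epsilon<|z|<1/\epsilon\}/\Gamma$, with $\Gamma\ne1$ acting freely on $S^3$, under which $(r^{-2}g,df)$ is $\epsilon$-close to $(\delta_{ij},0)$ in $C^{[1/\epsilon]}$ and $|f-f_o(x_0)|\le1$. A \emph{neck} is a chain of annuli of radii $r_j=e^{-j}r_0$, $0\le j\le J$, in which consecutive middle parts $A_j=\{e^{-2}<|z|<e^2\}$ meet. Since $\Gamma$ fixes only the origin, overlapping annuli are almost concentric. At each singular point of a vertex already found, we start with a small annulus around it and take a longest neck with $J\le100\ell$. Then $J\to\infty$.

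\emph{Step 1: the error terms.} At every stage we have overlapping pieces $A$, each a middle part or a scaled copy of a fixed compact regular domain in a vertex. Each has bounded geometry at its scale $r_A$, and $|f|\le C$ on it. By pseudolocality, \eqref{apriori}, and the conjugate heat equation, all scale-invariant derivatives of $\Rm$ and $f$ are bounded there.

Let $w_A$ be the mean of $w$ on $A$, and $w_0$ its mean on the root piece. Ne\v cas' inequality $\|w-w_A\|_{L^2}\le C\|dw\|_{H^{-1}}$ and \eqref{id1} give $\|w-w_A\|_{L^2(A)}\le C\|\Phi\|_{L^2(A)}$. Comparing means along the chain of pieces $A'$ from the root to $A$, we obtain
\[
r_A^2|w_A-w_0|\le C\sum_{A'}(r_A/r_{A'})^2\|\Phi\|_{L^2(A')} .
\]
The scales decrease geometrically along necks, so Young's inequality and \eqref{good} yield
\begin{equation}\label{L2}
\|\Phi\|_{L^2}+\|w-w_0\|_{L^2}\le C\eta
\end{equation}
on the union of the pieces. These norms are scale-invariant in dimension four. Interpolation therefore gives, for each $k$ and large $n$,
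\begin{equation}\label{ptwise}
r^{2+k}\big(|\nabla^k\Phi|+|\nabla^k(w-w_0)|\big)\le\eta^{0.99}.
\end{equation}

\emph{Step 2: decay along a neck.} Let $m_j=\sup_{A_j}(r_j^2|{\Rm}|+r_j|df|)$. We claim that there is $I$ such that, for all small $\epsilon$ and $I\le j\le J-I$,
\begin{equation}\label{three}
m_j\le\tfrac12\max_{|i|\le I}e^{-0.6|i|}m_{j+i}+I(r_j^2+\eta^{0.99}).
\end{equation}
Otherwise take counterexamples with $\epsilon\to0$ and $I\to\infty$, rescale to $r_j=1$, and divide $(\Rm,df)$ by $m_j$. We have the elliptic equations
\[
\Delta f=|\nabla f|^2-f+2+w-\tr\Phi,\qquad \Delta{\Rm}=\Rm*\Rm+\nabla^2(\Phi-\nabla^2f),
\]
the second written schematically. With \eqref{ptwise} they give a nonzero limit $(\mathsf R,\alpha)$ on $\IR^4\setminus\{0\}$. Its components are harmonic, $\mathsf R$ is divergence-free, and
\[
|z|^2|\mathsf R|+|z||\alpha|\le C\max(|z|^{0.6},|z|^{-0.6}).
\]
Homogeneous harmonic functions have degrees $0,1,\dots$ and $-2,-3,\dots$. Hence $\alpha=0$ and $\mathsf R=\mathsf R^0|z|^{-2}$ with $\mathsf R^0$ constant. The divergence condition reads $z^i\mathsf R^0_{ijkl}=0$, so $\mathsf R=0$. This contradiction proves \eqref{three}.

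Put $\varpi_j=e^{-j/2}+e^{-(J-j)/2}+\eta^{0.99}$. Applying \eqref{three} where $m_j/\varpi_j$ is largest, we find
\begin{equation}\label{decay}
m_j\le C\varpi_j,
\end{equation}
with $C$ independent of $\epsilon$. Elliptic estimates give the same decay for higher derivatives. Since also $m_j\le C\epsilon$, the oscillation of $f$ on the neck is at most $C\sqrt\epsilon$.

\emph{Step 3: the next vertex.} Suppose that a neck stops with $J+1\le100\ell$. Blow up at scale $r_J$ around a point of $A_J$, shifting time $-1$ to $0$. Apply Theorem \ref{bam} with the conjugate heat kernel $\nu'$ based at that point at a small time $\theta>0$. Its Nash entropy is bounded because the geometry near the base point is bounded \cite[Theorem 8.1]{Bam20a}.

By \eqref{apriori}, the original functions $e^{-f}$ subconverge on the regular part to a nonnegative solution of the conjugate heat equation. It is positive near the base point for $|t|<\theta$. Regular time-slices are connected, so it is positive everywhere by the strong maximum principle. The second inequality in \eqref{good} now shows that $\Ric+\nabla^2f=0$ in the limit. By \eqref{id1} and \eqref{id2}, the function $2\Delta f-|\nabla f|^2+R$ is then constant in space and time, and by \eqref{ptwise} the constant is zero. Thus $R+|\nabla f|^2=0$. As $R\ge0$ in the limit, $f$ is constant and $\Ric=0$ on the regular part.

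The $L^2$ bound for $R$ in \eqref{apriori} now gives $\iint|R|\,d\nu'dt\to0$ on compact intervals. Since $\frac d{dt}\int R\,d\nu'=2\int|{\Ric}|^2d\nu'$, Theorem \ref{bam}(3) applies, and the limit is a complete Ricci-flat orbifold $X'$. By \eqref{decay} the neck converges to an ALE end of $X'$. The complement of this end has strictly mean convex boundary, so it is compact by Laplacian comparison.

By Bishop--Gromov comparison, each orbifold group of $X'$ has order less than $|\Gamma|$, unless $X'=\IR^4/\Gamma$. In the latter case the neck could be prolonged. Indeed, by induction at most $|\Gamma_{x_0}|$ necks lie between $X'$ and the root, so $|f-f_o(x_0)|\le C|\Gamma_{x_0}|\sqrt\epsilon<1$. Hence the orders strictly decrease. We make $X'$ a vertex and continue. The process terminates, and the necks that do not stop are declared open. Everything below a singular point of $X_v$ collapses to that point at scale $r_v$, so different branches are disjoint.

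\emph{Step 4: coordinates.} We follow \cite{BKN,Ba}. On the simply connected cover of $A_j$, integrating an almost parallel coframe gives coordinates with $g_{ij}-\delta_{ij}=O(\varpi_j)$, and averaging makes them equivariant. Consecutive charts differ by $O(\varpi_j)$ from an orthogonal map. Rotating them successively and interpolating gives coordinates on the whole neck with
\[
|(g_{ij},f)-(\delta_{ij},f_{n,e})|\le Ce^{-d/2}+\eta^{0.98}
\]
in each scale-invariant $C^k$ norm, where $f_{n,e}$ is a value of $f$ at the middle.

These charts subconverge to charts on the ends of the vertices. Far out on an end, a correction of size $O(|z|e^{-d/5})$ makes the limit chart $f_v$-harmonic; this is a Neumann series with the flat inverse in the proof of Lemma \ref{linear}. We make the same correction on the neck, cut off at a quarter of the half-length, and adjust the embeddings of the bodies by $o(1)$ to match.

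On each open neck, interpolate to $(\delta_{ij},f_{n,e})$ at $j=[50\ell]$ and continue by this constant pair. This defines $u_n$. Properties (a) and (b) follow from the last display, smooth convergence on the vertices, and \eqref{ptwise}, once we know that $w_0=\Theta+O(\eta)$.

Let $\Omega\subset M_n$ be the region kept. Its boundary spheres have radius at most $C\eta^{50}$. The Poincar\'e inequality in \eqref{apriori}, applied to a cutoff across these spheres, gives $\nu(M_n\setminus\Omega)\le C\eta^{100}$. Integrating by parts and using Cauchy--Schwarz,
\[
\int_{M_n\setminus\Omega}(R+|\nabla f|^2+f-4)\,d\nu=\int_{M_n\setminus\Omega}(\tr\Phi+f-2)\,d\nu+O(\eta^{50})=O(\eta^{50}).
\]
Hence $\int_\Omega w\,d\nu=\W_n(1)+O(\eta^{50})$, and \eqref{L2} gives $w_0=\Theta+O(\eta)$. The modified regions contribute $O(\eta^{50})$ to \eqref{S} and $O(\eta^{50})\|\dot u\|_{L^\infty}$ to \eqref{dS}. This proves (c), and (d) follows from \eqref{L2}.
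\end{proof}

\section{Reduction to a Dulac function}

In this section the tree is fixed and all lengths are large.

\subsection{Necks of complex length}

We work on $N_{L^\circ}$ with $L^\circ$ real. A \emph{contour} assigns to each joined neck an odd function $\zeta_e:[-L_e^\circ,L_e^\circ]\to\mathbb C$ with
\[
\zeta_e'=1\ \text{ for }|\sigma|\ge L_e^\circ/2,\qquad|\re\zeta_e'-1|<\tfrac12,\qquad\|\zeta_e'\|_{C^{11}}<(L_e^\circ)^2 .
\]
Its length is $L_e=\zeta_e(L_e^\circ)$. In the formulas for $r$ and $r_v$ we replace $\sigma$ by $\zeta_e$ and use these lengths. We also use them in the factor $e^{-4\beta L_e}$ of $U_0^y$. The norms and $U_0$ remain those of $N_{L^\circ}$. The derivative $\partial_\sigma$ is replaced by $\partial=(\zeta_e')^{-1}\partial_\sigma$. Note that $d\ge L_e^\circ/2$ wherever $\zeta_e'\ne1$, so an arbitrarily small loss of weight absorbs all powers of $\|\zeta_e'\|_{C^{11}}$.

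For $\iota\in\{0,1\}$ let
\[
\D_\iota=(\partial+\iota)^2+2(\partial+\iota)+\Delta_{S^3},
\]
which represents $r^{2-\iota}\Delta_{\IR^4}r^\iota$. Suppose that each vertex carries an operator $\LL_v$ of Laplace type, equal to $\D_\iota+O(e^{-d/5})$ on its ends. By \cite{LM}, $\LL_v:H^{k+2}_\mu\to H^k_\mu$ is Fredholm for $0<\mu<1$, with kernel and cokernel independent of $k$ and $\mu$. Choose smooth compactly supported sections $\phi_j$ representing a basis of the cokernels, and smooth compactly supported functionals $\lambda=(\lambda_i)$ dual to a basis of the kernels. Let $\LL$ be obtained by cutting off the $\LL_v$ to $\D_\iota$ near $d=L_e^\circ/4$. Let $\bar h_e$ be the spherical harmonic component of degree $\iota$ of $h$ on the middle sphere of a joined neck.

\begin{Lemma}\label{linear}
Let $0<\mu'<\mu\le\frac18$ and $k\le8$. For $\phi\in H^k_\mu$ the problem
\[
\LL h=\phi+\sum a_j\phi_j,\qquad\lambda(h)=c,\qquad\bar h_e=0
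\]
has a unique solution $(h,a)$ with $h\in H^{k+2}_{\mu'}$, and $\|h\|_{k+2,\mu'}+|a|\le C(\|\phi\|_{k,\mu}+|c|)$. The constant is independent of $L^\circ$ and of the contour.
\end{Lemma}

\begin{proof}
On harmonics of degree $l$ we have $\D_\iota=(\partial+\iota+l+2)(\partial+\iota-l)$. Invert a factor $\partial-m$ by integrating the kernel $e^{m(\zeta(\sigma)-\zeta(\sigma'))}\zeta'(\sigma')$. We integrate from the upper end if $m>0$, from the lower end if $m<0$, and from $\sigma=0$ if $m=0$ (from $-\infty$ on an open neck). As $\re\zeta'>\frac12$, Schur's test gains a factor $(1+|m|)^{-1}$ for weights in $(0,\frac12)$, with an arbitrarily small loss of weight. Derivatives in $\sigma$ are recovered from the equation. We obtain a right inverse $G:H^k_\mu\to H^{k+2}_{\mu'}$ of $\D_\iota$ on each neck, uniformly bounded for $0<\mu'<\mu<\frac12$. It satisfies $\overline{G\phi}=0$, and $G\D_\iota h=h$ if $h$ vanishes near the boundary and $\bar h=0$.

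For existence put $h_0=\sum\chi_eG\phi$. The error $\phi-\LL h_0$ is bounded in $H^k_{1/5}$ and vanishes beyond the cutoff on joined necks. Solve for this error and for the constraint $\lambda$ on each vertex, at weight $\frac15$, and cut off near $d=L_e^\circ/8$. The remaining error is $o(1)$ in $H^k_\mu$ relative to the data. A Neumann series gives the solution and the estimate.

If $(h,a)$ solves the homogeneous problem, then applying $G$ to $\D_\iota(\chi_eh)$ shows that $\|h\|_{k+2,1/6}\le C\|h\|_{k+2,\mu'}$. So the part of $h$ in $\{d\ge L_e^\circ/8\}$ has norm $o(\|h\|_{k+2,\mu'})$. Cutting it off and using the estimate on the vertices gives $h=0$ and $a=0$.
\end{proof}

\subsection{The gauge-fixed functional}

Choose on each vertex a metric that is Euclidean in the end coordinates. For real lengths, these metrics scaled by $r_v^2$ glue to a metric $\hat g$ on $N_L$. Let $\Delta_{g,f}\varphi$ be the $f$-weighted tension field of a map $\varphi:(N_L,g)\to(N_L,\hat g)$, and put $V(u)=-\Delta_{g,f}\,\mathrm{id}$. The field $V_v=V(g_v,f_v)$ is supported in the body.

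\begin{Lemma}\label{gauge}
There are finitely many compactly supported vector fields $\xi_{v,j}$ on the vertices with the following property. Put $V_b=\sum_vr_v^{-2}(V_v+\sum_jb_{v,j}\xi_{v,j})$. After a diffeomorphism, the pairs $u_n$ of Proposition \ref{tree} satisfy $V(u_n)=V_{b_n}$ with $b_n\to0$. Properties (b)--(d) persist, with $k=3$ and up to constants, and (a) holds in $H^5_{5\beta}$.
\end{Lemma}

\begin{proof}
We solve $r(\Delta_{g,f}\varphi+V_b\circ\varphi)=0$ for $\varphi=\exp^{\hat g}(rZ)$ and replace $u_n$ by $\varphi_*u_n$. The linearizations on the vertices are as above with $\iota=1$, and we take for the $\xi_{v,j}$ representatives of their cokernels. Deep in the necks the equation is linear in $Z$. By (a), the error at $Z=0$ tends to zero in $H^8_{6\beta}$, and the linearization differs from $\LL$ by $o(1)$ as an operator $H^{10}_{5\beta}\to H^8_{6\beta}$. Lemma \ref{linear} and the contraction principle give solutions with $\|Z\|_{10,5\beta}+|b|\to0$.
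\end{proof}

Define
\[
\G_b(u)=\S(u)-\tfrac12\int|V(u)-V_b|^2d\nu,\qquad d\G_b(\dot u)=\int r^{-2}\langle P(U),\dot u\rangle_u\,d\nu,
\]
where $\langle\dot u,\dot u\rangle_u=\frac12|\dot g|^2-\varphi^2$ and $\varphi=\frac12\tr\dot g-\dot f$. At a flat metric with constant $f$, and to leading order at any pair, the linearizations are
\[
V'=\operatorname{div}\dot g-d\varphi,\qquad(\Ric+\nabla^2f)'=-\tfrac12\Delta\dot g+\tfrac12\mathcal L_{V'}g,\qquad(2\Delta f-|\nabla f|^2+R)'=-\Delta\varphi+\operatorname{div}V' .
\]
By \eqref{dS}, the principal part of the second variation of $\S$ is $\int(\langle\Delta\dot u,\dot u\rangle_u+|V'|^2)d\nu$, and the gauge term cancels $|V'|^2$.

It follows that $P=P_0+r^2P_1$, where $P_1$ has order zero and $P_0$ is analytic in $U$ and polynomial in its first two derivatives. Deep in a neck, $P_0$ has coefficients independent of $\sigma$, vanishes on constants, and has linearization $\D_0$ at $(\delta_{ij},\mathrm{const})$. The root solves $P=0$ and the other vertices solve $P_0=0$, for $b=0$. Their linearizations $\LL_v$ are of the type above with $\iota=0$.

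All of this makes sense for a contour, with $\zeta'd\sigma$ in place of $d\sigma$ in the integrals. Define $\phi_j(U)$ by requiring that, in the units of its vertex, the functional $\ell_j=\int r^{-2}\langle\phi_j(U),\cdot\rangle_u\,d\nu$ be independent of $U$, and that $\phi_j(U)=\phi_j$ at $(g_v,f_v)$. For small $y=(y_e,y_e',b,c)$ we consider
\begin{equation}\label{problem}
U=U_0^y+h,\qquad P(U)=\sum a_j\phi_j(U),\qquad\lambda(h)=c,\qquad\bar h_e=0 .
\end{equation}

The map $h\mapsto P(U_0^y+h)-\LL h$ is holomorphic and uniformly bounded from a fixed ball of $H^5_{2\beta}$ to $H^3_{3\beta}$, because quadratic terms have weight $4\beta$. Its value and derivative at $0$ are $O(|y|+e^{-c\min L_e^\circ})$. By Lemma \ref{linear} and the contraction principle, \eqref{problem} has a unique solution in a fixed small ball of $H^5_{2\beta}$. It is holomorphic in $y$ and in the contour, and
\begin{equation}\label{better}
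\|h\|_{5,5\beta/2}+|a|\le C(|y|+e^{-c\min L_e^\circ}).
\end{equation}
Moreover, any $\tilde h$ in this ball with the same constraints satisfies
\begin{equation}\label{stab}
\|\tilde h-h\|_{5,2\beta}+|a|\le C\|P(U_0^y+\tilde h)\|_{3,3\beta}.
\end{equation}
Set $F=\G_b(U)$ and $A_j=r_v^2a_j$, where $v$ is the vertex of $\phi_j$. Then
\begin{equation}\label{EL}
d\G_b|_U=\sum A_j\ell_j .
\end{equation}

\subsection{Dependence on the lengths}

\begin{Proposition}\label{isdulac}
Let $N_0=4/\beta$. Then $F$ and the $A_j$ are Dulac functions of $(L/N_0,y)$.
\end{Proposition}

\begin{proof}
We treat $F$; the proof for $A_j$ is the same. For real contours near $\zeta=\sigma$, a change of variable turns \eqref{problem} into the problem on $N_L$ with $\zeta=\sigma$. By uniqueness and \eqref{better}, $F$ then depends only on $(L,y)$. The contours form a convex open set on which $F$ is holomorphic, so this holds for all contours. Their lengths cover the box $|\re L_e-L_e^\circ|<L_e^\circ/10$, $|\im L_e|<4(L_e^\circ)^2$. The functions obtained from different $L^\circ$ extend the same real-analytic function. They therefore define one bounded holomorphic function on some $D(\Lambda)^k\times B$.

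It remains to check the hypothesis of Proposition \ref{criterion}. Fix a neck $e$ and an integer $m$. Take $L^\circ=\re L$ with $L_e^\circ$ large, and a contour with $\re\zeta'=1$. Choose $m$ separated unit intervals in $(1,L_e^\circ/4)$, and let $I_l$ be the union of the $l$-th interval and its mirror image. Let $\omega_l$ be even cutoffs with disjoint supports, equal to $1$ near $I_l$. We modify the problem in two ways.
\begin{itemize}
\item For $\varepsilon\in\{0,1\}^m$ and each $l$ with $\varepsilon_l=1$, add to $\zeta_e'$ a purely imaginary even bump supported in $I_l$ which raises $L_e$ by $2\pi\sqrt{-1}N_0$.
\item For $s\in\mathbb C^m$ put $\kappa=1+\sum(s_l-1)\omega_l$. On the neck, replace $P$ by $\D_0+\kappa(P-\D_0)$ and multiply the integrand of $\G_b$ by $\kappa$.
\end{itemize}
The contraction argument had a factor $e^{-\beta d}$ to spare, so it and \eqref{better} remain valid for $|s_l|\le e^{\beta L_e^\circ/8}$. We obtain functions $F_\varepsilon(s)$ which are holomorphic and uniformly bounded on this polydisc.

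Suppose that $s_l=0$. Near $I_l$ the equation is $\D_0U=0$, so $U$ is a series in integer powers of $e^\zeta$. Substituting the contour with the other value of $\varepsilon_l$ in this series changes nothing outside $I_l$. Neither $r$ nor $e^{-4\beta L_e}$ changes there either. The result solves the other problem, and it lies in the ball of uniqueness by \eqref{better}. As $I_l$ does not contribute to the integral, $F_\varepsilon(s)$ is independent of $\varepsilon_l$ when $s_l=0$. Therefore
\[
\mathsf D_e^mF=\sum_\varepsilon(-1)^{m-|\varepsilon|}F_\varepsilon(1,\dots,1)=\sum_\varepsilon(-1)^{m-|\varepsilon|}\sum_{s\in\{0,1\}^m}(-1)^{m-|s|}F_\varepsilon(s).
\]
The inner sum is an average of $\partial_{s_1}\cdots\partial_{s_m}F_\varepsilon$, which is $O(e^{-m\beta L_e^\circ/8})$ by Cauchy's estimate.
\end{proof}

For $L$ near $L^\circ$ we shall use the contours $\zeta_e'=1+(L_e-L_e^\circ)\chi(\sigma)$, with a fixed even bump $\chi$ supported in $|\sigma|\le1$. Differentiate \eqref{problem} in $L_e$ at $L^\circ$. The inhomogeneous terms come from $h$ on $|\sigma|\le1$, from $e^{-4\beta L_e}$, and from $r^2$ below the middle of the neck. By \eqref{better} they are $O(e^{-\beta L_e/4})$ in $H^3_{9\beta/4}$. So Lemma \ref{linear} gives
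\begin{equation}\label{dL}
\|\partial_{L_e}U\|_{L^\infty}\le Ce^{-\beta L_e/4},\qquad\|\partial_yU\|_{L^\infty}\le C .
\end{equation}

\section{The \L ojasiewicz inequality}

\begin{proof}[Proof of Theorem \ref{loj}]
Choose $\tau_n$ as in Section 3. If the theorem fails, then $E_n>0$ and $\psi_j'(E_n)\delta_n<1$ for every $j$ and all large $n$. Since $\psi_j'=o(\psi_{j+1}')$, it follows that
\begin{equation}\label{contra}
\psi_j'(E_n)\,\eta\to0\ \text{ for every }j,\qquad\text{and so}\quad\eta\le E_n\log^2E_n .
\end{equation}

Take $u_n$ from Proposition \ref{tree} and Lemma \ref{gauge}, and work on $N_{L_n}$. Since (a) holds at weight $5\beta$, there are $y_n\to0$ such that $U_n=U_0^{y_n}+\tilde h$, where $\tilde h$ satisfies the constraints in \eqref{problem} and tends to zero in $H^5_{2\beta}$. As $V(u_n)=V_{b_n}$, the functionals $\G_b$ and $\S$ agree to first order at $(u_n,b_n)$. Put $k=U_n-U(L_n,y_n)$. By (b) and \eqref{stab},
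\[
\|k\|_{5,2\beta}+\sum|A_j(L_n,y_n)|\le C\eta^{0.9}.
\]

This estimate loses a power of $\eta$, which we recover by adding variables. Let
\[
\tilde F(L,y,z)=F(L,y)+\sum z_j^3A_j(L,y),\qquad z_{n,j}=\ell_j(k)^{1/3}.
\]
The Dulac function $\tilde F$ does not depend on $n$. On a complex ball of fixed radius around $(L_n,y_n)$ define $\Psi(L,y)=\G_b(U(L,y)+k)$, using the contours of \eqref{dL}. By \eqref{EL} and Taylor's formula,
\[
\Psi-\tilde F(\cdot,\cdot,z_n)=O(\eta^{1.8}),
\]
and by Cauchy's estimate the same holds for first derivatives at the center.

At the center, $\Psi=\S(u_n)$ and $d\Psi=d\S_{u_n}(\dot u)$, where $\dot u$ is the induced variation of the pair. For a variation of $y$, $\dot u$ is bounded. For a variation of $L_e$, \eqref{dL} shows that $\dot u=O(e^{-\beta L_e/4})$ except at and below the middle of the neck $e$. There it is bounded, and that region has volume $O(e^{-4L_e})$. Thus (d) gives
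\[
|\partial_y\Psi|\le C\eta,\qquad|\partial_{L_e}\Psi|\le C\eta e^{-\beta L_e/4}+C\eta^2 .
\]
Also $|\partial_z\tilde F|\le C\eta^{1.5}$ and $e^{L_e/(2N_0)}=e^{\beta L_e/8}\le\eta^{-0.1}$. Together with (c), we conclude that at $(L_n/N_0,y_n,z_n)$
\[
|\nabla\tilde F|_*\le C\eta,\qquad|\tilde F|=E_n+O(\eta^{1.8})=(1+o(1))E_n .
\]
By \eqref{contra}, this contradicts Theorem \ref{dulac}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Otherwise there are such shrinkers with entropies $\mu_n\to\Theta$ and $\mu_n\ne\Theta$. The canonical flow of a closed shrinker contracts to a point, so its soliton measure is its singular conjugate heat kernel, and $\W_n\equiv\mu_n$. By Theorem \ref{bam}, a subsequence converges to a shrinker of diameter at most $D$. Theorem \ref{loj} then gives $0\ge1$. For Einstein metrics the diameter is bounded by Myers' theorem, and the entropy is the logarithm of the volume plus a constant.
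\end{proof}

\section{Uniqueness of the tangent flow}

We treat both settings together. Let $\Theta$ be the limit of $\W$ as $s\to\infty$, and put
\[
E(s)=|\W-\Theta|,\qquad\delta(s)^2=E(s)-E(s+1).
\]
Along the modified flow $|\partial_s\bar g_s|=2|\Phi|$, and the pull-back of $\nu$ is constant. Let $(X,g_o,f_o)$ be the compact tangent shrinker. Let $K\subset X$ be the complement of small open balls of equal radius around the singular points.

\begin{Lemma}\label{rigid}
Let $(X',g',f')$ be another tangent shrinker. Any isometric embedding of the interior of $K$ into $X'_{\rm reg}$ that preserves the potentials extends to an isometry $X\to X'$.
\end{Lemma}

\begin{proof}
Solitons are real analytic \cite{Iv}, so the orthonormal frame bundles $Q,Q'$ of $X,X'$ are complete analytic Riemannian manifolds. The embedding lifts to the part of $Q$ over the interior of $K$. By \cite[Chapter VI, Theorem 6.3]{KN}, the lift extends to a local isometry on the universal cover of each component of $Q$. We have removed only tubular neighborhoods of submanifolds of codimension four, which does not change the fundamental group. So the extension descends to a covering $Q\to Q'$. By analyticity it is $O(4)$-equivariant and preserves the potentials. Both soliton measures have mass one, so it has one sheet.
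\end{proof}

\begin{Lemma}\label{local}
Suppose that, after rescaling to $\tau=1$, the geometry and $f$ are bounded on a two-sided parabolic neighborhood of a point at time $s$. Then $|\nabla^k\Phi|\le C_k(\delta(s-1)+\delta(s))$ at that point.
\end{Lemma}

\begin{proof}
Write $\delta=\delta(s-1)+\delta(s)$. On the neighborhood $\|\Phi\|_{L^2}\le C\delta$, so interpolation gives $|\Phi|^2=O(\delta)$ in every interior $C^k$ norm. By \eqref{id1}, $dw=O(\delta)$ in $H^{-1}$. By \eqref{id2}, $dw$ solves a linear backward parabolic system with right-hand side $O(\delta)$, so $dw=O(\delta)$ in every interior $C^k$ norm. The forward equation for $\Phi$ in \eqref{id2} now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}, Theorem \ref{main2}, and Corollary \ref{rate}]
There are $s_n\to\infty$ and embeddings $\iota_n:K\to M$ under which $\bar g_{s_n}$ and the measure converge smoothly to those of $X$. Choose $\epsilon_n\to0$ so slowly that
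\[
\|\iota_n^*\bar g_{s_n}-g_o\|_{C^2(K)}+\psi_j(E(s_n-2))=o(\epsilon_n)\quad\text{for every }j,
\]
where $\psi_j(0)=0$. Let $s_n'\le\infty$ be the first time after $s_n$ at which $\|\iota_n^*\bar g_s-g_o\|_{C^2(K)}=\epsilon_n$.

Take any finite $s_n''\in[s_n,s_n']$. By pseudolocality and Theorem \ref{bam}(1), every tangent flow along a subsequence of $s_n''$ contains the interior of $K$, with its potential. By Lemma \ref{rigid} this tangent flow is $X$, and $\iota_n(K)$ stays away from its singular points. This has two consequences for large $n$.
\begin{enumerate}[(i)]
\item Lemma \ref{local} applies on $\iota_n(K)\times[s_n,s_n']$ with uniform constants.
\item There is $j$, independent of $n$, such that for all $s\in[s_n-2,s_n'+2]$ either $E(s+1)=0$ or $\psi_j'(E(s+1))\delta(s)\ge1$.
\end{enumerate}
Indeed, if (ii) failed for every $j$, a diagonal sequence would contradict Theorem \ref{loj}.

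For these $s$ we claim that
\begin{equation}\label{tele}
\delta(s)\le C\big(\psi_j(E(s))-\psi_j(E(s+1))\big).
\end{equation}
If $E(s+1)>E(s)/2$, this follows from $\delta\le\psi_j'(E(s+1))\delta^2$. Otherwise it follows from $\delta\le\sqrt{E(s)}$ and $\sqrt x\ll x\psi_j'(x)$. Summing \eqref{tele} and using (i), we see that $\iota_n^*\bar g_s$ moves by at most $C\psi_j(E(s_n-2))=o(\epsilon_n)$ in $C^2(K)$ during $[s_n,s_n']$. Hence $s_n'=\infty$ for large $n$. Every sequence tending to infinity has a subsequence with $s_n''\ge s_n$, so every tangent flow associated with $\nu$ is $X$. Tangent flows at infinity do not depend on the base point \cite[Theorem 1.5]{CMZ}, and Theorem \ref{main1} follows.

By (ii), $E(s)-E(s+1)\ge E(s+1)^2$, so $E(s)\le C/s$. For fixed large $n$, (i) and \eqref{tele} show that $\iota_n^*\bar g_s$ converges in each $C^k(K)$ at the rate $1/\log_js$. The limit embeds isometrically in $X$. As $n\to\infty$ these embeddings subconverge to isometries of $X$, which preserve $K$, so their images contain any given compact subset of the interior of $K$. Composing $\iota_n$ with the inverse of such an embedding proves Corollary \ref{rate}.

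Finally, let $\nu'$ be another singular conjugate heat kernel in setting (2). In the flows rescaled at $s_n$, choose cutoffs $0\le\chi_n\le1$ at time $-2$ which exhaust $X_{\rm reg}$, have supports of bounded diameter, and satisfy
\[
\int\big(|\nabla\chi_n|^2+\chi_n(1-\chi_n)\big)dg\to0,\qquad\int\chi_n\,d\nu_{-2}\to1 .
\]
Let $m_n(x)$ be the integral of $\chi_n$ against the conjugate heat kernel based at $(x,-1)$. By Perelman's monotonicity, \eqref{apriori} holds uniformly for these kernels. Thus $m_n(1-m_n)\to0$ uniformly on $M$. Since $M$ is connected and $\int m_n\,d\nu_{-1}\to1$, we get $m_n\to1$ uniformly, and so $\int\chi_n\,d\nu'_{-2}\to1$. Both $\nu_{-2}$ and $\nu'_{-2}$ have bounded variance, so their $W_1$-distance is bounded. In the original flow this means that $d_{W_1}(\nu_t,\nu_t')\to0$ along a sequence $t\to0$. This distance is nondecreasing in $t$ \cite{Bam20a}, so $\nu'=\nu$.
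\end{proof}

\appendix

\section{Proof of Theorem \ref{dulac}}

The notation here is independent of Sections 3--6. We show that the points where the gradient is nearly minimal on a level set lie on curves with controlled asymptotics. The first two lemmas are in the tradition of \cite{Il} and have close counterparts in \cite{OA}.

\subsection{Fields of germs}

A \emph{sector} is a set $\{t=e^{\sigma+i\vartheta}:\sigma>\sigma_0,\ |\vartheta|<\frac\pi2-\omega(\sigma)\}$, where $\omega\ge e^{-\sigma/3}$ is continuous, decreasing, and integrable.

\begin{Lemma}\label{PL}
A holomorphic function on a sector which is $O(e^{-N\re t})$ for every $N$ vanishes.
\end{Lemma}

\begin{proof}
Let $a_j=20\,\omega((j-1)\log2)$ and $t(z)=z+\sum_{j\ge j_0}a_j2^jz/(2^j+z)$, with $\sum_{j\ge j_0}a_j<\frac12$. If $\re z>0$ and $2^j\le|z|\le2^{j+1}$ with $j\ge j_0$, then $|z|/2\le|t|\le2|z|$ and $\re t\ge\re z+a_j|z|/8$. So $t$ maps a half-plane into the sector, and the Phragm\'en--Lindel\"of theorem applies.
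\end{proof}

A \emph{good field} is a field $\HH\supset\IR(t)$ of germs of holomorphic functions on sectors, real on the real axis and closed under $d/dt$, with two properties.
\begin{itemize}
\item Each element has a limit in $\IR\cup\{\infty\}$ as $t\to\infty$ in some sector.
\item If $a,b\in\HH$ tend to $+\infty$, then $\log_jb\le a$ for some $j$ and all large real $t$.
\end{itemize}
In particular $\HH$ is a Hardy field. The field generated by $t$ and the convergent Laurent series in $e^{-t}$ is good.

\begin{Lemma}\label{fields}
Let $\HH$ be a good field.
\begin{enumerate}[(1)]
\item Adjoining a real algebraic germ gives a good field.
\item If $\mu$ is real, $\mu'\in\HH$, and $\mu=o(t)$, then $\re\mu=o(\re t)$ on some sector.
\item If $\ell\in\HH$ and $\ell/t\to+\infty$, then the inverse function $t(\ell)$ maps some sector into any given one. Hence $\HH$ is good in the variable $\ell$.
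\end{enumerate}
\end{Lemma}

\begin{proof}
(1) A root continues to a sector on which the discriminant has no zero. Divide the equation of an element by its largest coefficient. Its limit points then lie in a finite set, so it has a limit by connectedness. An infinite element lies between two powers of an element of $\HH$.

Write $\dot b=tb'$. If $b\in\HH$ is integrable in $\sigma$, then $|b|\le\omega_1(\sigma)$ on a sector, with $\omega_1$ decreasing and integrable. Indeed, $b_1=\pm b+1/t$ dominates $b$, and $\dot b_1/b_1$ has a limit in $[-1,0]$, so $|b_1(t)|\le Cb_1(|t|)$.

(2) Apply this to $t\mu''$. Put $\epsilon=\mu/t$. Since $(t\dot\epsilon)'=t\mu''$, we get $|\dot\epsilon|+|\im\epsilon|\le C\omega_2$ with $\omega_2=e^{-\sigma/2}+\omega_1(\sigma/2)$. Choose a sector with $\omega/\omega_2\to\infty$ and use $\re\mu=\re t\re\epsilon-\im t\im\epsilon$.

(3) Continue the inverse along circular arcs by $d\log t/d\log\ell=\kappa:=\ell/\dot\ell$. The limit of $\kappa$ lies in $[0,1]$. If it is less than $1$, then $|\arg t|$ stays below a constant less than $\pi/2$. Otherwise $b=1-\kappa$ is positive and not integrable, so $\dot b/b\to0$ and $\arg b\to0$. Then $0<\re\kappa<1$, so $|\arg t|\le|\arg\ell|$ and $\log|t|\ge\frac12\log|\ell|$. It suffices to replace $\omega(\sigma)$ by $\omega(\sigma/2)$.
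\end{proof}

\subsection{Sequences as points}

Fix a nonprincipal ultrafilter and let ${}^*\IR$ be the corresponding ultrapower. A \emph{point} $p=(p_n)$ is a sequence of real points in one subdomain. It is \emph{standard} if it is constant for almost all $n$. Let $\RR$ be the ring generated by the Dulac functions and the $L_i$; it is closed under differentiation. Put
\[
I(p)=\{H\in\RR:H(p)=0\},\qquad K_p=\operatorname{Frac}\RR(p)\subset{}^*\IR .
\]
The \emph{dimension} of $p$ is the corank of $\{dH(p):H\in I(p)\}$. We call $p$ \emph{tame} if there is a tuple $G$ in $I(p)$ with independent differentials at $p$ such that, for almost all $n$, the whole of $I(p)$ vanishes on $\{G=0\}$ near $p_n$. For positive infinite $T$, let $v_T(a)$ be the standard part of $-T^{-1}\log|a|$.

A \emph{good curve} is a holomorphic map $\gamma$ from a sector to a subdomain, real on the real axis, such that $\RR\circ\gamma$ lies in a good field, and either $t$ is one of the $L_i\circ\gamma$ or $\gamma$ is analytic in $e^{-t}$. A point \emph{lies on} $\gamma$ if it is $\gamma(t)$ with $t$ infinite.

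\begin{Proposition}\label{points}
Every point $p$ is tame. Moreover:
\begin{enumerate}[(a)]
\item If $T$ is infinite and all $L_i(p)=o(T)$, then there is a point $q$ such that $v_T(p-q)>0$ and $v_T=0$ on $K_q^\times$.
\item If $\dim p=0$, then $p$ is standard. If $\dim p=1$, then $p$ lies on a good curve.
\end{enumerate}
\end{Proposition}

We argue by induction on the number $k$ of lengths, for all $m$ at once. Two observations will be used.

\emph{Generic maxima} (cf.\ \cite{Kh}). Let $V$ be a manifold cut out transversally by elements of $\RR$. Let $\phi\in\RR$, let $U>0$ be a quotient of elements of $\RR$, and put $\xi=(e^{-L},y)$. By parametric transversality, for almost every vector $b$ the critical points of $Ue^{b\cdot\xi}$ on $V$, and those on the regular levels of $\phi|_V$, are cut out transversally. The equations lie in $\RR$ and come from a finite list. So a sequence of critical points of the first kind has dimension $0$, and one of the second kind has dimension at most $1$.

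\emph{Sliding.} Let $q$ be tame, with manifold $V=\{G=0\}$. Split the coordinates as $(x,z)$, with $\partial_zG(q)$ invertible. Suppose that $|p-q|$ is smaller than every positive element of $K_q$. By the implicit function theorem we can move $q$ in $V$ until $x(q)=x(p)$. This preserves $I(q)$ and tameness, and changes the elements of $K_q^\times$ by factors $1+o(1)$.

We shall apply the next lemma in two situations.
\begin{enumerate}[(A)]
\item $T=L_1(p)=\max L_i(p)$ is infinite. Let $a_i$ be the standard part of $L_i(p)/T$. Renumber so that $a=(a_1,\dots,a_r)$ is a basis of $\sum\mathbb Qa_i$, and put $L'=(L_1,\dots,L_r)$. For $i>r$ write $a_i=\alpha_i\cdot a$ and $L_i=\alpha_i\cdot L'\pm\lambda_i+\mathrm{const}$. We take $\lambda_i=L_i$ if $a_i=0$, and otherwise arrange $\lambda_i(p)>\Lambda+1$. Use the coordinates $(\lambda;1/L_1,\dots,1/L_r,y)$, and let $\RR'$ be the ring with the $k-r$ lengths $\lambda$. As $\lambda_i(p)=o(T)$, the induction hypothesis gives a tame point $q$ for $\RR'$ as in (a).
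\item $\RR'=\RR$, the point $q$ is tame, and $|p-q|$ is smaller than every positive element of $K_q$. After sliding, $p\ne q$. We put $T=-\log|p-q|$ and $r=a=1$, and let $L'$ be an auxiliary variable with value $T$.
\end{enumerate}
In both cases $v=v_T$ is trivial on $K_q$, where $K_q$ and $I(q)$ refer to $\RR'$.

\begin{Lemma}\label{step}
There is a tame point $p'$ for $\RR$ such that $v(p-p')=\infty$ and $v$ is finite on $K_{p'}^\times$. Its dimension is at least $\dim q$, and is larger in case (B). If $\dim p'=1$ in case (A), then $p'$ lies on a good curve.
\end{Lemma}

\begin{proof}
Write $c^\alpha=e^{-\alpha\cdot L'}$ and call $a\cdot\alpha$ the weight of $\alpha$. Each $H\in\RR$ has an asymptotic expansion
\begin{equation}\label{exp}
H\sim\sum_{\alpha\in\Sigma}H_\alpha c^\alpha,\qquad H_\alpha\in\RR'[1/U],
\end{equation}
where $\Sigma\subset\mathbb Q^r$ is a monoid with finitely many generators, all of positive weight. In case (A) we take $U=\prod_{j\le r}L_j^{-1}\prod e^{-\lambda_i}$. In case (B) the expansion is trivial and $U=\prod e^{-L_i}$.

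We shall multiply $U$ by finitely many further elements of $\RR'\setminus I(q)$. We include a Jacobian minor of the manifold $V$ of $q$ and the defining functions of a real box around $q$. We then square $U$ and restrict $V$ to the part of the box where $U>0$. The positive superlevel sets of $U$ in $V$ are then compact.

In case (A) we have $dL_1|_V\ne0$ at $q$. Otherwise, by tameness, $L_1$ is constant on the component of $q_n$. Generic maxima on these components would form a nonstandard point of dimension $0$, contrary to the induction hypothesis. So we may take $1/L_1$ among the coordinates $x$ on $V$, and slide $q$. In both cases we now write $p=q+z(p)$, with $v(z(p))>2\epsilon$ for a small rational $\epsilon>0$.

\emph{Step 1: the formal equations.} Let $\mathfrak q=\{H\in\RR:v(H(p))=\infty\}$. Choose a longest tuple $G$ in $\mathfrak q$ such that, for some splitting $z=(z',z'')$, the minor $\Delta=\det\partial_{z''}G$ is not in $\mathfrak q$. Let $Z=\{G=0,\ \Delta\ne0\}$, a manifold with local coordinates $(x,z')$. Consider the vector fields $\Delta\partial_{z_j'}$, corrected in the $z''$ directions so that they annihilate $G$. By maximality they preserve $\mathfrak q$.

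Let $\mathbb K=\{v>-\infty\}/\{v=\infty\}$, a complete valued field. Let $K$ and $K_1$ be the real closures in ${}^*\IR$ of $K_q$ and $K_q(c)$, where $c=c(q)$. Distinct monomials $c^\alpha$ have distinct valuations. Hence the closure $\mathcal K$ of $K[c^{\mathbb Q^r}]$ in $\mathbb K$ is a complete field with residue field $K$ and divisible value group. It is therefore real closed, and $K[c^{\mathbb Q^r}]$ is dense in $K_1$. By \eqref{exp}, the Taylor series $\hat H$ of $H(q+z)$ belongs to the Tate algebra $\mathcal T=\mathcal K\langle e^{\epsilon T}z\rangle$. It computes $H(q+z)$ in $\mathbb K$ whenever $v(z)\ge\epsilon$.

The ring $\mathcal T$ is Noetherian and Jacobson, and its residue fields are finite over $\mathcal K$ \cite{BGR}. Choose a maximal ideal $\mathfrak m$ which contains the kernel of evaluation at $z(p)$ but not $\hat\Delta$. In the completion at $\mathfrak m$, the functions $(\hat G,z')$ are formal coordinates. All $z'$-derivatives of an element of $\hat{\mathfrak q}$ vanish at $\mathfrak m$, so the element lies in $(\hat G)$ there. By faithful flatness there is $W\in\mathcal T$ of norm at most one with
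\begin{equation}\label{W}
W(z(p))\ne0,\qquad W\hat{\mathfrak q}\subset(\hat G).
\end{equation}

\emph{Step 2: moving to an explicit point.} Fix an integer $N>1+v((\hat\Delta W)(z(p)))$. Approximate $\hat G$ and $\hat\Delta W$ to order $20N$ by polynomials $G^\circ$ and $W^\circ$ over $K_1$. The open semialgebraic set
\[
S=\{z:\ |z|<e^{-2\epsilon T},\ |G^\circ|<e^{-10NT},\ |W^\circ|>e^{-NT}\}
\]
is defined over $K_1$ and contains $z(p)$. Its semialgebraic components are defined over $K_1$ \cite{BCR}. So $z(p)$ is joined in $S$, by a semialgebraic path, to a point $P$ with coordinates in $K[c^{\mathbb Q^r}]$. This path is a sequence of ordinary paths.

Newton's method in $z''$ defines a continuous map $\pi$ on $S$ with $q+\pi(z)\in Z$ and $v(\pi(z)-z)\ge9N$. Put $p'=q+\pi(z(p))$. Then $v(p-p')=\infty$, and $p'$ is joined in $Z$ to $q+\pi(P)$. By \eqref{W}, $\hat{\mathfrak q}$ vanishes at $\pi(P)$.

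\emph{Step 3: varying the base point.} Let $b_0c^{\alpha_0}$ be the leading term of $\hat\Delta(P)$. After enlarging $U$, the coefficients of $P$ and $1/b_0$ lie in a ring
\[
A=(\RR'/I(q))[1/U][\theta]\subset K,
\]
where the minimal polynomial of $\theta$ is monic with invertible discriminant. Add the exponents of $P$ to $\Sigma$, and then the elements of positive weight in $\Sigma-\alpha_0$ and $\Sigma-2\alpha_0$. The monoid remains finitely generated. Hensel's lemma in $A[[\Sigma]]$ represents $\pi(P)$ by a series $\hat z$. Since $A[[\Sigma]]$ embeds in $\mathbb K$, we have $\hat H(\hat z)=0$ in $A[[\Sigma]]$ for all $H\in\mathfrak q$.

Choose $\kappa>0$ such that replacing $a$ by any $a'$ with $|a'-a|\le\kappa$ changes the weights on $\Sigma$ by factors between $\frac12$ and $2$. Consider a complex point $q'$ in a subdomain for both rings, together with a root $\theta$ and, in case (B), a value of $L'$. Call it \emph{admissible} if it is a zero of $I(q)$, the number $T'=\re L_1'$ is positive infinite, and
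\[
\log|U(q')|=o(T'),\qquad|\re L'/T'-a|\le\kappa .
\]
Evaluation at such a point is a continuous homomorphism on $A[[\Sigma]]$ for $v_{T'}$, compatible with \eqref{exp}. Thus $v_{T'}(\Delta)\le2N$ and $v_{T'}(G)\ge5N$ at $q'+P(q')$. Newton's method gives a point $\varsigma(q')$ of the complexification of $Z$, with the same $x$ as $q'$ and with $z'=P'(q')$. The map $\varsigma$ is an ordinary holomorphic map on the open set where Newton's conditions hold. At admissible points it is represented by $\hat z$, so
\begin{equation}\label{flat}
v_{T'}\big(H(\varsigma(q'))\big)=\infty\qquad\text{for all }H\in\mathfrak q .
\end{equation}
On a component of the complexification of $V$ where $I(q)$ vanishes, admissibility persists in a ball of radius $e^{-T'}$. By Cauchy's estimate, \eqref{flat} also holds for all $x$-derivatives of $H\circ\varsigma$.

\emph{Step 4: exact vanishing.} We claim that, for almost all $n$, every $H\circ\varsigma$ with $H\in\mathfrak q$ vanishes near $q_n$.

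In case (B), the points $(q,L')$ with $L'\ge T$ are admissible. For fixed $n$, so are the points $(q_n,L')$ with $\re L'$ infinite. Apply \eqref{flat} and Lemma \ref{PL} in the variable $L'$, and continue analytically back to $L'=T_n$.

In case (A), include in $U$ a factor vanishing on $|L'/L_1-a|=\kappa/2$. Take a generic $b$ and the component of $q_n$ in
\[
V\cap\{L_1=T_n\}\cap\big\{Ue^{b\cdot\xi}>\tfrac12(Ue^{b\cdot\xi})(q_n)\big\}.
\]
Any sequence of points in these components is admissible, so $\theta$ and $\varsigma$ continue along paths to the maxima of $Ue^{b\cdot\xi}$. The maxima form a nonstandard point of dimension at most one. By induction it lies on a good curve $\gamma$ for $\RR'$. The relations $\log U=o(L_1)$ and $\lambda_i=o(L_1)$ hold at this point, hence along $\gamma$, because its field is a Hardy field.

By Lemma \ref{fields}(1) and (3), we may adjoin $\theta$ and use $t=L_1$ as the parameter. Apply Lemma \ref{fields}(2) to $\log U$ and to $L_j-a_j't$, where $a_j'=\lim L_j/t$. It shows that $\gamma(t)$ is admissible for all infinite $t$ in a sector. Here the lengths comparable to $t$ lie in a subdomain because $\re t\ge c|t|^{2/3}$. By \eqref{flat} and Lemma \ref{PL}, $H\circ\varsigma$ and all its derivatives vanish on $\gamma$. Analytic continuation back to $q_n$ proves the claim.

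Since $\mathfrak q$ is preserved by the vector fields of Step 1, it now vanishes on $Z$ near $\varsigma(q_n)$, and hence near $p_n'$. Thus $I(p')=\mathfrak q$, the point $p'$ is tame, and $\dim p'$ equals $\dim q$ plus the number of variables $z'$.

\emph{Step 5: the case without variables $z'$.} Here $\pi$ is locally constant, so $p'=\varsigma(q)$ and $z(p)=\hat z$ in $\mathbb K$. In case (B), $\hat G$ does not involve $c$. Differentiating $\hat G(\hat z)=0$ in $c$ gives $\hat z=0$, which contradicts $v(z(p))=1$. So the dimension increases in case (B).

In case (A), $q$ is not standard, so $\dim p'=1$ forces $\dim q=1$ and $p'=\varsigma(q)$. Then $q$ lies on a good curve $\gamma$, which we parametrize by $t=L_1$ as above, and $p'$ lies on $\varsigma\circ\gamma$. Along this curve each $H\in\RR$ either vanishes or has the form $b\,c^\alpha(1+o(1))$ on a sector, with $b\in A\setminus\{0\}$. By Lemma \ref{fields}(2), $\log|bc^\alpha|=(-a\cdot\alpha+o(1))\re t$. So a quotient of two such functions is exponentially small, exponentially large, or asymptotic to an element of the field of $\gamma$. The field of these quotients contains $t=L_1$ and is closed under $d/dt$, by implicit differentiation of $G=0$. It is therefore good.
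\end{proof}

\begin{proof}[Proof of Proposition \ref{points}]
If some $L_i(p)$ is infinite, let $p^1$ and $T_1$ be given by case (A); then $\dim p^1\ge1$. Otherwise let $p^1$ be the standard part of $p$ and $T_1=1$. Slide $p^j$, and if it differs from $p$, apply case (B) with $T_{j+1}=-\log|p-p^j|$ to obtain $p^{j+1}$. The dimensions increase, so the process ends at $p$, which is therefore tame.

For (a), take $q=p^j$ with the largest $j$ such that $T_j=o(T)$. For (b), dimension zero forces $p$ to be its standard part. In dimension one, either $p=p^1$ comes from case (A), and Lemma \ref{step} applies, or all $L_i(p)$ are finite. In the latter case $p$ lies on a half-branch of a real analytic curve germ, which we parametrize analytically by $e^{-t}$.
\end{proof}

\subsection{The gradient inequality}

Suppose that a sequence $p_n$ as in Theorem \ref{dulac} exists. It lies in a compact box $Q=[\Lambda',\infty]^k\times\prod[y_j^-,y_j^+]$. The functions $F$ and $|\nabla F|_*$ extend continuously to $Q$, and $F$ is a Dulac function on each face. By Sard's theorem and a small perturbation, we may assume that $F(p_n)$ is a regular value on every open face.

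Let $U=(|\nabla F|_*^2+F^2)^{-1}$. For generic $b$, let $q_n$ maximize $Ue^{b\cdot\xi}$ on $Q\cap\{F=F(p_n)\}$. Since $U(q_n)\ge cU(p_n)$ and $x\psi_j'(x)\to0$, we still have
\begin{equation}\label{last}
\psi_j'(|F|)\,|\nabla F|_*\to0\quad\text{along }q_n,\text{ for every }j .
\end{equation}
Almost all $q_n$ lie in one open face, where they form a nonstandard point of dimension at most one. By Proposition \ref{points} it lies on a good curve. Along the curve $F\to0$ and $F\not\equiv0$.

For large $j$, each of the functions $y_i$ and $e^{-L_i/2}$ differs from its limit by $o(\psi_j(|F|))$, by the second property of good fields. Hardy fields can be closed under logarithms and square roots, so l'H\^opital's rule gives the same comparison for the derivatives. Hence
\[
|F'|\le2|\nabla F|_*\Big(\sum|y_i'|+\sum|(e^{-L_i/2})'|\Big)=o\big(|\nabla F|_*\,\psi_j'(|F|)\,|F'|\big).
\]
Thus $\psi_j'(|F|)|\nabla F|_*\to\infty$ along the curve, contradicting \eqref{last}.\qed

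\section{Proof of Proposition \ref{criterion}}

First consider one length, with $F$ taking values in a Banach space. Suppose that $\phi=O(e^{-\lambda\re L})$ on $D(\Lambda')\cap\{\re L>R\}$, where $l-1<\lambda<l$ for an integer $l$. For $0<\im L<2\pi$ set
\[
\Psi(L)=\frac1{2\pi i}\int_R^\infty\frac{e^{l(s-L)}}{1-e^{s-L}}\,\phi(s)\,ds .
\]
Deforming the path shows that $\Psi=O(e^{-\lambda\re L})$ on a slightly wider strip for $\re L>R+1$, and that $\mathsf D\Psi=\phi$. This equation extends $\Psi$ to $D(\Lambda')\cap\{\re L>R+1\}$ at the cost of a factor $(\re L)^2$.

Apply this $m$ times to $\mathsf D^mF=O(e^{-(N+1)\re L})$. We find $\Psi=O(e^{-N\re L})$ with $\mathsf D^m(F-\Psi)=0$. Therefore $F-\Psi=\sum_{j<m}L^j\phi_j(e^{-L})$, where the $\phi_j$ are holomorphic on a punctured disc. They have logarithmic growth, so they extend to $0$. Their Taylor series give the expansion of $F$, and its term of order zero is constant because $F$ is bounded.

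In general this gives the expansion in $L_i$, with coefficients bounded and holomorphic on subdomains in the other variables. Let $j\ne i$ and choose $m$ with $\mathsf D_j^mF=O(e^{-2N\re L_j})$. Taking the geometric mean of the estimates in $L_i$ and $L_j$, we see that $e^{NL_j}\mathsf D_j^mF$ is bounded and satisfies the hypothesis in $L_i$. So its coefficients are bounded. By uniqueness of expansions, the coefficients of $F$ satisfy the hypothesis in $L_j$. Induction on $k$ completes the proof.\qed

\begin{thebibliography}{Bam20a}
\bibitem[Bam20a]{Bam20a} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem[Bam20b]{Bam20b} R. Bamler, \emph{Compactness theory of the space of super Ricci flows}, arXiv:2008.09298.
\bibitem[Bam20c]{Bam20c} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
\bibitem[BL26]{BL} R. Bamler and Y. Lai, \emph{Cylindrical Ricci flows and the PDE-ODI principle}, arXiv:2611.29246.
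\bibitem[Ba90]{Ba} S. Bando, \emph{Bubbling out of Einstein manifolds}, T\^ohoku Math. J. 42 (1990).
\bibitem[BKN89]{BKN} S. Bando, A. Kasue, and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).
\bibitem[Bi13]{Bi} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. 192 (2013).
\bibitem[BCR98]{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem[BGR84]{BGR} S. Bosch, U. G\"untzer, and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem[CMZ21]{CMZ} P.-Y. Chan, Z. Ma, and Y. Zhang, \emph{On Ricci flows with closed and smooth tangent flows}, arXiv:2109.14763.
\bibitem[CL25]{CL} K. Choi and Y. Lai, \emph{Convergence of Ricci flow and long-time existence of harmonic map heat flow}, arXiv:2504.02804.
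\bibitem[CM25]{CM} T. Colding and W. Minicozzi, \emph{Singularities of Ricci flow and diffeomorphisms}, Publ. Math. IH\'ES (2025).
\bibitem[DO24]{DO} A. Deruelle and T. Ozuch, \emph{Orbifold singularity formation along ancient and immortal Ricci flows}, arXiv:2410.16075.
\bibitem[FL25]{FL} H. Fang and Y. Li, \emph{Strong uniqueness of tangent flows at cylindrical singularities in Ricci flow}, arXiv:2510.20320.
\bibitem[HN14]{HN} H.-J. Hein and A. Naber, \emph{New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).
\bibitem[Il91]{Il} Yu. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Amer. Math. Soc., 1991.
\bibitem[Iv96]{Iv} T. Ivey, \emph{Local existence of Ricci solitons}, Manuscripta Math. 91 (1996).
\bibitem[Kh91]{Kh} A. Khovanskii, \emph{Fewnomials}, Amer. Math. Soc., 1991.
\bibitem[KN63]{KN} S. Kobayashi and K. Nomizu, \emph{Foundations of differential geometry, I}, Interscience, 1963.
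\bibitem[Ku98]{Ku} K. Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier 48 (1998).
\bibitem[Li26a]{Li1} Y. Li, \emph{Parametrization of ancient Ricci flows with smooth compact tangent shrinkers}, arXiv:2610.30939.
\bibitem[Li26b]{Li2} Y. Li, \emph{Strong uniqueness of generalized cylindrical tangent flows}, arXiv:2611.41106.
\bibitem[LYZ26]{LYZ} Y. Li, L. Yan, and W. Zhang, \emph{On the geometry of asymptotically conical Ricci shrinkers (II): strong uniqueness}, arXiv:2610.41345.
\bibitem[LM85]{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem[Lu10]{Lu} P. Lu, \emph{A local curvature bound in Ricci flow}, Geom. Topol. 14 (2010).
\bibitem[OA26]{OA} OpenAI, \emph{Path selection and an elliptic inequality on degenerating Ricci-flat trees}, preprint, September 2026, github.com/openai/math.
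\bibitem[Oz22]{Oz} T. Ozuch, \emph{Noncollapsed degeneration of Einstein 4-manifolds, I and II}, Geom. Topol. 26 (2022).
\bibitem[Per02]{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem[S83]{S83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem[SW15]{SW15} S. Sun and Y. Wang, \emph{On the K\"ahler--Ricci flow near a K\"ahler--Einstein metric}, J. Reine Angew. Math. 699 (2015).
\end{thebibliography}

\end{document}
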